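\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\e}{\varepsilon}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Var}{Var}

\title[Quantitative homogenization of first-passage percolation]{Quantitative homogenization of first-passage percolation: the variance determines the rate}
\author{Claude}
\date{Autonomous unpublished manuscript}

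\begin{document}

\begin{abstract}
We consider first-passage percolation on $\Z^d$, $d\ge2$, with independent, identically distributed weights that have an exponential moment and whose zeros are subcritical. Let $g$ be the limiting norm. We prove that the nonrandom fluctuation $\E T(0,x)-g(x)$ and the standard deviation of $T(0,x)$ obey exactly the same power-like upper bounds, with no logarithmic loss. Any such bound implies exponential concentration of $T(0,x)$ around $g(x)$ at the same scale. Nothing is assumed about the limit shape. It follows that the upper exponents of the random fluctuations, the nonrandom fluctuations and the shape fluctuations coincide. It also follows that $\E T(0,x)-g(x)=O(\sqrt{|x|/\log|x|})$ in all directions, which improves the bound $O(\sqrt{|x|\log|x|})$ to a subdiffusive one.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation and setting}
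Let $d\ge2$, and attach independent, identically distributed weights $\omega_e\ge0$ to the nearest-neighbor edges of $\Z^d$. The passage time between two vertices is
\[
T(x,y)=\inf\Big\{\sum_{e\in\Gamma}\omega_e:\ \Gamma\text{ is a lattice path from }x\text{ to }y\Big\}.
\]
We extend $T$ to $\R^d\times\R^d$ by rounding coordinates down. We work under the standard Assumption (A1) of Section \ref{sec:prelim}: the weights have an exponential moment, and the edges of weight zero are subcritical. There is then a deterministic norm $g$ such that, almost surely,
\begin{equation}\label{eq:hom}
\e\,T(0,x/\e)\longrightarrow g(x)\qquad\text{as }\e\to0 .
\end{equation}
This is the basic lattice model for the homogenization of a convex Hamilton--Jacobi equation in a random medium. We refer to \cite{Kes86,ADH17} for background.

This paper is about the speed of convergence in \eqref{eq:hom}. Put $h(x)=\E T(0,x)$. The error $T(0,x)-g(x)$ has a random part and a nonrandom part, whose sizes are
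\[
V(x):=\sqrt{\Var T(0,x)}\qquad\text{and}\qquad D(x):=h(x)-g(x).
\]
The two are expected to be of the same order. If $V(x)\approx|x|^\chi$ and $D(x)\approx|x|^\gamma$, the prediction reads
\begin{equation}\label{eq:conj}
\gamma=\chi .
\end{equation}
It goes back to the physics literature on growth processes \cite{KM90}, and is discussed in \cite{ADH15} and \cite[Chapter 3]{ADH17}. On the lattice it has been derived only from unproved hypotheses.

Our first aim is to prove \eqref{eq:conj} for the upper exponents, with no hypothesis beyond (A1), in a form that loses only constant factors. Our second aim is to close the gap between the known bounds on $V$, which are $o(\sqrt{|x|})$, and the known bounds on $D$, which are not.

\subsection{Discussion and statement of the main results}
We begin with what happens in a periodic medium. There the two-point cost is subadditive, and by a curve-cutting lemma of Burago \cite{Bur92} it is also superadditive along rays, up to a constant:
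\begin{equation}\label{eq:periodic}
2h(x)\le h(2x)+C .
\end{equation}
Iterating \eqref{eq:periodic} shows that $h-g$ is bounded. Tran--Yu \cite{TY21} obtained the optimal rate for convex Hamilton--Jacobi equations in this way. Ding--Ekren--Han--Zitridis \cite{DEHZ26} carried the method to control problems over random paths. They write the value as an expected two-point cost, and they apply sub- and superadditivity to each sample. When the cost depends on further variables, they cut the path into pieces and freeze those variables on each piece.

In a random medium, Kesten \cite{Kes93} proved $V(x)\le C\sqrt{|x|}$. Benjamini--Kalai--Schramm \cite{BKS03}, Bena\"im--Rossignol \cite{BR08} and Damron--Hanson--Sosoe \cite{DHS14,DHS15} improved this, in increasing generality, to
\[
V(x)\le C\sqrt{|x|/\log|x|}.
\]
For the nonrandom part, Alexander \cite{Ale97} proved $D(x)\le C\sqrt{|x|}\log|x|$. The best bound known to us is
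\begin{equation}\label{eq:old}
D(x)\le C\sqrt{|x|\log|x|},
\end{equation}
due to Damron--Kubota \cite{DK16} and Tessera \cite{Tes18}. These arguments take a union bound over polynomially many points at which a geodesic might be cut. They therefore lose a logarithmic factor, and they need a concentration inequality rather than a variance bound. Our first result removes both restrictions.

\begin{theorem}\label{thm:main}
Assume (A1). Let $\sigma\colon[1,\infty)\to(0,\infty)$ be such that $\sigma(t)/t^\alpha$ is nondecreasing and $\sigma(t)/t^\beta$ is nonincreasing, for some $0<\alpha\le\beta<1$. With $x$ ranging over $\Z^d\setminus\{0\}$, the following are equivalent.
\begin{enumerate}
\item[(i)] There are numbers $c_x$ such that the family $(T(0,x)-c_x)/\sigma(|x|)$ is tight.
\item[(ii)] $\sup_x V(x)/\sigma(|x|)<\infty$.
\item[(iii)] $\sup_x D(x)/\sigma(|x|)<\infty$.
\item[(iv)] There is $c>0$ such that, for all $x$ and all $t\ge0$,
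\[
\P\big(|T(0,x)-g(x)|\ge t\,\sigma(|x|)\big)\le2e^{-ct}.
\]
\end{enumerate}
\end{theorem}

Combined with the known variance bound, this improves \eqref{eq:old} by a full factor $\log|x|$.

\begin{theorem}\label{thm:rate}
Assume (A1). There are $C,c>0$ such that, for all $x\in\Z^d$ with $|x|\ge2$ and all $t\ge0$,
\[
0\le\E T(0,x)-g(x)\le C\sqrt{\frac{|x|}{\log|x|}},\qquad
\P\bigg(|T(0,x)-g(x)|\ge t\sqrt{\frac{|x|}{\log|x|}}\bigg)\le2e^{-ct}.
\]
\end{theorem}

To state the relation between exponents, set
\[
\mathfrak e[F]=\limsup_{x\in\Z^d,\ |x|\to\infty}\frac{\log(1+F(x))}{\log|x|}\qquad\text{for }F\colon\Z^d\to[0,\infty),
\]
and let $\|X\|_\psi=\inf\{b>0:\E e^{|X|/b}\le2\}$. Define
\[
\chi=\mathfrak e[V],\qquad \gamma=\mathfrak e[D],\qquad
\chi_\psi=\mathfrak e\big[\|T(0,\cdot)-h\|_\psi\big],\qquad
\chi'=\mathfrak e\big[|T(0,\cdot)-g|\big].
\]
Thus $\chi_\psi$ is the concentration exponent used by Chatterjee \cite{Cha13}. The a priori random number $\chi'$ is the shape fluctuation exponent of Newman--Piza \cite{NP95}.

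\begin{theorem}\label{thm:exp}
Assume (A1). Then $\gamma=\chi=\chi_\psi$, and $\chi'=\chi$ almost surely.
\end{theorem}

These are upper exponents, taken over all directions at once. We do not prove that the upper limits are limits, and we do not improve the bound $\chi\le1/2$. The three theorems are proved in Section \ref{sec:final}.

\subsection{Outline of the proof, methods, and a corollary}
We follow the scheme of \cite{TY21}, also used in \cite{DEHZ26}: cut each path and iterate a doubling inequality. In those papers the two-point cost is deterministic. Here it is random, and the cut points depend on it. We therefore freeze the cut points before taking expectations. We move them to a deterministic set whose cardinality does not grow with $|x|$.

We start from any bound $\|T(0,x)-g(x)\|_\psi\le\rho(|x|)$, and we show that it improves itself if $V$ or $D$ is much smaller than $\rho$.

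\medskip\noindent
\textit{Step 1. (Freezing the endpoints)}\\
Consider the displacements $w$ for which the detour $0\to x+w\to2x$ costs at most a multiple of $\rho(|x|)$ in the norm $g$. They form, essentially, a symmetric convex body $M$. Its shape is unknown, but it is always covered by $C\delta^{-d}$ translates of $\delta M$. By homogeneity, a displacement in $\delta M$ is cheap when it is combined with a forward step $\delta x$. A chaining argument then moves any point of $M$ to a net of bounded size at a small cost (Lemma \ref{lem:chain}). It also shows that geodesics stay in a dilate of $M$ (Proposition \ref{prop:confine}).

\medskip\noindent
\textit{Step 2. (Superadditivity of the mean)}\\
We halve a geodesic by Burago's lemma and freeze the cut points. Only boundedly many passage times remain, so a variance bound is enough to replace them by their means. This yields a version of \eqref{eq:periodic}, and shows that $V\ll\rho$ implies $D\ll\rho$ (Section \ref{sec:upper}).

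\medskip\noindent
\textit{Step 3. (The converse bound)}\\
The body $M$ also provides two disjoint parallel corridors, each containing a chain of geodesics, such that switching between them is cheap. Choosing the faster corridor gains an amount governed by $V$. Since $h\ge g$, it follows that $D\ll\rho$ implies $V\ll\rho$ (Section \ref{sec:lower}).

\medskip\noindent
\textit{Step 4. (Improvement of the tails)}\\
Cutting into many short and nearly independent pieces shows that the far tails of $T(0,x)-g(x)$ are much lighter than $\rho$ predicts. If the first moment is small as well, $\rho$ can be replaced by $\frac34\rho$ (Section \ref{sec:final}).

\medskip
Step 1 has a consequence for the wandering of geodesics. Newman--Piza \cite{NP95} bounded the wandering exponent in a direction of curvature by $(1+\chi')/2\le3/4$. We obtain a bound in terms of the variance, again with no loss.

\begin{corollary}\label{cor:wander}
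Assume (A1), and let $\sigma$ satisfy the equivalent conditions of Theorem \ref{thm:main}. Let $\nu$ minimize $g$ on the Euclidean unit sphere, and let $\Delta_r$ be the largest distance from the line $\R\nu$ to a vertex of a geodesic for $T(0,r\nu)$. There are $C,c>0$ such that
\[
\P\big(\Delta_r>t\sqrt{r\sigma(r)}\big)\le Ce^{-ct^2}+Ce^{-cr}\qquad\text{for all }r,t\ge1 .
\]
In particular, $\Delta_r=O\big(r^{3/4}(\log r)^{-1/4}\big)$ in probability.
\end{corollary}

\subsection{Related work and outlook}
The closest result on \eqref{eq:conj} for the lattice is that of Auffinger--Damron--Hanson \cite{ADH15}. They obtain the relation under the hypothesis that the fluctuation exponent exists in a strong sense, which includes exponential concentration at the exponent of the variance. Chatterjee's proof of the KPZ relation \cite{Cha13} rests on a hypothesis of the same kind. Theorem \ref{thm:exp} shows that concentration at the upper variance exponent is automatic.

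More is known when the limit shape is a Euclidean ball. Alexander \cite{Ale20} removed the logarithmic loss in isotropic models, assuming exponential concentration. For rotationally invariant planar models, Basu--Sidoravicius--Sly \cite{BSS23} proved stretched exponential concentration at the scale of the standard deviation, together with matching bounds on the nonrandom fluctuations. Their comparison holds scale by scale, and in that respect it is finer than ours. For the lattice model, the curvature that these arguments use is not known. In directed models, Alexander \cite{Ale11} and Alexander--Zygouras \cite{AZ13} obtained subdiffusive rates along the axis of symmetry, with an extra iterated logarithm. For continuum Hamilton--Jacobi equations, algebraic rates were proved in \cite{ACS14}.

Several of our tools come from this literature. Coarse-graining cut points by means of cheap transversal moves is an idea of \cite{Ale11,AZ13}. Stepping back and chaining over dyadic scales to control passage times between regions is a method of \cite{BSS14}. The improvement of tails by splitting paths appears in \cite{GH23,BSS23}. Step 3 combines the sums of blocks of \cite{ADH15} with the comparison of disjoint cylinders in \cite{Cha13,AD14}. The bodies $M$ are a version of the Macbeath regions of convex geometry \cite{Mac52}. To our knowledge, what is new is to run the chaining in the norm defined by $M$, which makes curvature unnecessary, and to couple it with Burago's lemma, which keeps the number of cuts bounded.

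It remains open whether the exponents exist as limits, and whether they depend on the direction. Our argument also does not distinguish between scales that grow more slowly than every power.

\medskip
Section \ref{sec:prelim} contains the assumptions and the results that we quote. Sections \ref{sec:freeze}--\ref{sec:final} carry out the four steps in order. The elementary lemmas of Section \ref{sec:prelim} are proved in the appendix.

\section{Notation, assumptions and preliminary facts}\label{sec:prelim}

\subsection{Notation}
We write $|\cdot|$ for the supremum norm and $|\cdot|_2$ for the Euclidean norm on $\R^d$. We set $Q(u,r)=u+[-r,r]^d$, and $[u]\in\Z^d$ is obtained by rounding down each coordinate of $u$. A geodesic for $T(u,v)$ is a self-avoiding path from $[u]$ to $[v]$ that attains the infimum. A path or an edge lies in a set if its vertices do. For a random variable $X$, $\|X\|_q$ is the $L^q$ norm and $\|X\|_\psi$ is the norm defined before Theorem \ref{thm:exp}. Finally, $\cD=\{1,2,4,8,\dots\}$.

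\subsection{Assumptions}
The first assumption concerns the medium, and the second the scale.

\medskip\noindent
(A1) We have $d\ge2$, and $\P(\omega_e=0)<p_c(d)$, the critical probability of bond percolation on $\Z^d$. Moreover, $\E e^{\lambda\omega_e}<\infty$ for some $\lambda>0$.

\medskip\noindent
(A2) The function $\sigma\colon[1,\infty)\to(0,\infty)$ satisfies
\[
(t/r)^\alpha\le\sigma(t)/\sigma(r)\le(t/r)^\beta\qquad\text{for }1\le r\le t .
\]

\medskip
The exponents $0<\alpha\le\beta<1$ are fixed from now on. Increasing $\beta$ if needed, we take $\beta\ge3/4$. A function satisfying (A2) is extended to $[0,1)$ by its value at $1$. Unless we say otherwise, the constants $C,c>0$ depend only on $d$, the law of $\omega_e$, $\alpha$ and $\beta$.

\subsection{Preliminary facts}
We use the following published results.

\begin{proposition}\label{prop:known}
Assume (A1).
\begin{enumerate}
\item \textup{(\cite{Kes86}; see also \cite{ADH17})} The function $g$ is a norm, and $h\ge g$ on $\Z^d$.
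\item \textup{(\cite[Proposition 5.8]{Kes86})} There is $c_0>0$ with the following property. For every $m\ge1$, the probability that some self-avoiding path from $0$ has at least $m$ edges and total weight less than $c_0m$ is at most $Ce^{-cm}$.
\item \textup{(\cite[Theorem 1.1]{DHS14})} $\|T(0,x)-h(x)\|_\psi\le C\sqrt{|x|/\log|x|}$ for $x\in\Z^d$, $|x|\ge2$.
\item \textup{(\cite[Theorem 3.2]{Ale97})} $D(x)\le C\sqrt{|x|}\log|x|$ for $x\in\Z^d$, $|x|\ge2$.
\end{enumerate}
\end{proposition}

By (2) and the Borel--Cantelli lemma, geodesics exist almost surely. We also use Harris's inequality \cite{Har60}: two square integrable nondecreasing functions of independent random variables have nonnegative covariance.

The extended $T$ satisfies the triangle inequality, and $T(u,v)$ has the law of $T(0,[v]-[u])$. Hence, for $u,v\in\R^d$,
\begin{equation}\label{eq:round}
\begin{gathered}
|\E T(u,v)-h(v-u)|\le C,\qquad |h(u)-h(v)|\le C(1+|u-v|),\\
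h(u+v)\le h(u)+h(v)+C .
\end{gathered}
\end{equation}

Recall that $\|X\|_8\le C\|X\|_\psi$ and $\P(|X|\ge t)\le2e^{-t/\|X\|_\psi}$. We need three further properties of this norm.

\begin{lemma}\label{lem:orlicz}
\begin{enumerate}
\item If $\|X_i\|_\psi\le b$ for $1\le i\le N$, then $\|\max_i|X_i|\|_\psi\le b\log_2(2N)$.
\item Suppose in addition that the $X_i$ can be divided into $r$ families, each consisting of independent variables. Then $\sum_i|X_i|\le Nb\log(4N)+W$ for some $W\ge0$ with $\|W\|_\psi\le rb$.
\item Let $L$ take values in $\cD$, with $\P(L=\ell)\le Ce^{-c\ell}$. Then $\|L\|_\psi\le C$. For arbitrary random variables $(X_\ell)_{\ell\in\cD}$, which may depend on $L$,
\[
\|X_L\|_\psi\le C\sup_\ell\|X_\ell\|_\psi,\qquad \E|X_L|\le C\sup_\ell\|X_\ell\|_2 .
\]
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:local}
There is an integer $\Lambda\ge3$, depending only on $d$ and the law of $\omega_e$, such that the following holds whenever $m\ge1$ and $u,v\in\R^d$ satisfy $|v-u|\le m$. With probability at least $1-Ce^{-cm}$, every geodesic for $T(u,v)$ lies in $Q(u,\Lambda m)$. If $T_m(u,v)$ denotes the passage time over paths in $Q(u,\Lambda m)$, then
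\[
\|T(u,v)\|_\psi\le Cm\qquad\text{and}\qquad\|T_m(u,v)-T(u,v)\|_\psi\le C .
\]
\end{lemma}

The last ingredient is the cutting lemma of Burago \cite{Bur92}.

\begin{lemma}\label{lem:burago}
Let $\xi\colon[0,t]\to\R^k$ be continuous. There are $k$ intervals $[a_i,b_i]\subset[0,t]$, possibly reduced to points, such that
\[
\sum_{i=1}^k\big(\xi(b_i)-\xi(a_i)\big)=\tfrac12\big(\xi(t)-\xi(0)\big).
\]
\end{lemma}

\section{Freezing the endpoints and confinement of geodesics}\label{sec:freeze}

\subsection{Majorants and cheap displacements}

\begin{definition}
A function $\rho$ is a \emph{majorant} if it satisfies (A2), $\rho(1)\ge1$, and
\begin{equation}\label{eq:major}
\|T(u,v)-g(v-u)\|_\psi\le\rho(|v-u|)\qquad\text{for all }u,v\in\R^d .
\end{equation}
\end{definition}

Until the end of Section \ref{sec:improve}, $\rho$ is a majorant. It is essential that no constant depends on $\rho$. Given $x\in\R^d$ with $|x|\ge1$, we write
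\[
n=|x|,\qquad R=\rho(n).
\]
Note that $R\ge n^\alpha$. Choose a linear functional $p$ with $p\le g$ and $p(x)=g(x)$, and set
\[
s(y)=g(y)-p(y),\qquad S(u,v)=T(u,v)-p(v-u).
\]
The function $s$ is nonnegative, convex and positively homogeneous, and $s(x)=0$. In particular,
\begin{equation}\label{eq:mono}
s(y+tx)\le s(y)\qquad\text{for }y\in\R^d,\ t\ge0 .
\end{equation}
The function $S$ satisfies the triangle inequality and is additive along geodesics. Moreover,
\[
S(u,v)-s(v-u)=T(u,v)-g(v-u),\qquad S(0,x)=T(0,x)-g(x).
\]

For $\ell\in\cD$, define
\[
M_\ell=\big\{w\in\R^d:\ |w|\le n,\ \ s(x+w)\le\ell R,\ \ s(x-w)\le\ell R\big\}.
\]
This is a compact, convex, symmetric neighborhood of $0$ that contains $x$. It increases with $\ell$ and equals $Q(0,n)$ for large $\ell$. By homogeneity,
\begin{equation}\label{eq:cheap}
s(tx+w)\le t\ell R\quad\text{and}\quad|tx+w|\le2tn\qquad\text{for all }t>0,\ w\in tM_\ell .
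\end{equation}

For $\delta\in(0,1]$, fix a maximal $\delta$-separated subset of $\Lambda M_\ell$ for the norm with unit ball $M_\ell$. Comparing volumes shows that it has at most $(3\Lambda/\delta)^d$ points. For $u\in\Lambda M_\ell$, let $\pi_{\ell,\delta}u$ be a point of this set with $u-\pi_{\ell,\delta}u\in\delta M_\ell$. When $\ell$ and $\delta$ are understood, we put
\[
u^\pm=\pi_{\ell,\delta}u\pm3\delta x,\qquad\cG_{\ell,\delta}=\{(u^-,v^+):u,v\in\Lambda M_\ell\}.
\]
The set $\cG_{\ell,\delta}$ is deterministic, and
\begin{equation}\label{eq:net}
\#\cG_{\ell,\delta}\le(3\Lambda/\delta)^{2d},\qquad|u^\pm-u|\le4\delta n,\qquad|v^+-u^-|\le(2\Lambda+6)n .
\end{equation}
We also record that
\begin{equation}\label{eq:rem}
(v-u+8\delta x)-(v^+-u^-)\in2\delta x+2\delta M_\ell .
\end{equation}

Let $\tau$ be the largest weight of an edge in $Q(0,(\Lambda+5)n)$. If $n\ge\delta^{-2}$, then Lemma \ref{lem:orlicz}(1) gives
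\begin{equation}\label{eq:tau}
\|1+\tau\|_\psi\le C\log(2n)\le Cn^{\alpha/2}\le C\delta^\alpha R .
\end{equation}

\subsection{The freezing estimate}
The next lemma replaces all pairs of endpoints by pairs in $\cG_{\ell,\delta}$ simultaneously.

\begin{lemma}\label{lem:chain}
Let $\ell\in\cD$, $\delta\in(0,1]$ and $n\ge\delta^{-2}$. There is a random variable $Z_{\ell,\delta}\ge0$ with $\|Z_{\ell,\delta}\|_\psi\le C\delta^{\alpha/2}R$ such that
\[
S(u^-,v^+)\le S(u,v)+6\delta\ell R+Z_{\ell,\delta}\qquad\text{for all }u,v\in\Lambda M_\ell .
\]
\end{lemma}

\begin{proof}
Let $\delta_j=2^{-j}\delta$, and let $J\ge0$ be the least integer with $\delta_Jn\le1$. For $v\in\Lambda M_\ell$, put $v_j=\pi_{\ell,\delta_j}v+3\delta_jx$. Then $v_0=v^+$ and
\[
v_j-v_{j+1}\in\tfrac32\delta_jx+\tfrac32\delta_jM_\ell .
\]
By \eqref{eq:cheap}, we have $|v_j-v_{j+1}|\le3\delta_jn$ and
\[
S(v_{j+1},v_j)\le\tfrac32\delta_j\ell R+Y_j,\qquad
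Y_j:=\max_{v\in\Lambda M_\ell}\big|T(v_{j+1},v_j)-g(v_j-v_{j+1})\big| .
\]
The maximum involves at most $(6\Lambda/\delta_j)^{2d}$ deterministic pairs. For $j<J$ we have $\delta_jn>1$, so \eqref{eq:major}, Lemma \ref{lem:orlicz}(1) and (A2) give
\[
\|Y_j\|_\psi\le C\log(2/\delta_j)\,\rho(3\delta_jn)\le C\log(2/\delta_j)\,\delta_j^\alpha R\le C\delta_j^{\alpha/2}R .
\]
Finally, $|v_J-v|\le4$, so $S(v,v_J)\le C(1+\tau)$. The triangle inequality along $v,v_J,v_{J-1},\dots,v_0$ yields
\[
S(v,v^+)\le3\delta\ell R+\sum_{j<J}Y_j+C(1+\tau).
\]
The last two terms do not depend on $v$. By \eqref{eq:tau} and summation of a geometric series, their sum has $\psi$-norm at most $C\delta^{\alpha/2}R$.

The points $u_j=\pi_{\ell,\delta_j}u-3\delta_jx$ satisfy $u_{j+1}-u_j\in\frac32\delta_jx+\frac32\delta_jM_\ell$. The same argument along $u_0,\dots,u_J,u$ therefore gives the same bound for $S(u^-,u)$. We conclude from $S(u^-,v^+)\le S(u^-,u)+S(u,v)+S(v,v^+)$.
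\end{proof}

\subsection{Confinement of geodesics}
Let $\Omega_x$ be the event that every geodesic for $T(0,x)$ lies in $Q(0,\Lambda n)$. By Lemma \ref{lem:local}, $\P(\Omega_x^c)\le Ce^{-cn}$, and hence
\begin{equation}\label{eq:bad}
\|n\one_{\Omega_x^c}\|_\psi\le C .
\end{equation}
On $\Omega_x$, let $L$ be the least $\ell\in\cD$ such that all these geodesics lie in $\Lambda M_\ell$. Off $\Omega_x$, set $L=1$. Put $n_0=2^{12}$.

\begin{proposition}\label{prop:confine}
If $n\ge n_0$, then $\P(L=\ell)\le Ce^{-c\ell}$ for all $\ell\in\cD$.
\end{proposition}

\begin{proof}
We may assume $\ell\ge2$. Take $\delta=1/64$, so that $n\ge\delta^{-2}$. Let $Y$ be the maximum of $|T(u^-,v^+)-g(v^+-u^-)|$ over $\cG_{\ell,\delta}$. By \eqref{eq:net}, $\|Y\|_\psi\le CR$. For $u,v\in\Lambda M_\ell$, it follows from \eqref{eq:rem}, \eqref{eq:cheap} and Lemma \ref{lem:chain} that
\begin{equation}\label{eq:unif}
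s(v-u+8\delta x)\le s(v^+-u^-)+2\delta\ell R\le S(u,v)+8\delta\ell R+Z_{\ell,\delta}+Y .
\end{equation}

Suppose that $L=\ell$. Then some vertex $u$ of some geodesic belongs to $\Lambda M_\ell\setminus\Lambda M_{\ell/2}$. Since $|u|\le\Lambda n$, this means that
\[
s(\Lambda x+u)+s(\Lambda x-u)>\Lambda\ell R/2\ge\ell R .
\]
Apply \eqref{eq:unif} to the pairs $(0,u)$ and $(u,x)$, and use \eqref{eq:mono}. Since $S(0,u)+S(u,x)=S(0,x)$, we obtain
\[
s(\Lambda x+u)+s(\Lambda x-u)\le S(0,x)+\tfrac14\ell R+2Z_{\ell,\delta}+2Y .
\]
Thus the event $\{L=\ell\}$ forces $S(0,x)+2Z_{\ell,\delta}+2Y>\frac34\ell R$. The left-hand side has $\psi$-norm at most $CR$, uniformly in $\ell$, and the claim follows.
\end{proof}

\section{Superadditivity and rate of convergence of the mean}\label{sec:upper}

In this section we assume that, for some $\kappa>0$,
\begin{equation}\label{eq:smallV}
V(z)\le\kappa\rho(|z|)\qquad\text{for all }z\in\Z^d .
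\end{equation}
The following is the counterpart of \eqref{eq:periodic}.

\begin{lemma}\label{lem:half}
Assume \eqref{eq:smallV}. Let $k=d+1$, $0<\delta\le1/(16k)$ and $\theta=\frac12+8k\delta$. If $x\in\R^d$ and $n\ge\max\{n_0,\delta^{-2}\}$, then
\begin{equation}\label{eq:half}
D(\theta x)\le\tfrac12D(x)+C\big(\delta^{\alpha/2}+\kappa\delta^{-d}\big)R .
\end{equation}
\end{lemma}

\begin{proof}
\textit{Step 1.} (Cutting one sample.) We work on $\Omega_x$. Let $\Gamma_0,\Gamma_1,\dots$ be the vertices of a geodesic for $T(0,x)$. Apply Lemma \ref{lem:burago} to the piecewise linear interpolation of $j\mapsto(\Gamma_j,T(0,\Gamma_j))\in\R^k$, and round the endpoints of the intervals down to integers. We obtain vertices $u_i,v_i$, $1\le i\le k$, of the geodesic, with $u_i$ no later than $v_i$, such that
\begin{equation}\label{eq:cut}
\Big|\sum_i(v_i-u_i)-\frac x2\Big|\le C,\qquad
\sum_iS(u_i,v_i)\le\tfrac12S(0,x)+C(1+\tau).
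\end{equation}
All of these vertices lie in $\Lambda M_L$.

\smallskip\noindent
\textit{Step 2.} (Freezing and reassembling.) Form $u_i^-$ and $v_i^+$ at the level $\ell=L$. By \eqref{eq:rem} and \eqref{eq:cut}, there is $r\in2k\delta x+2k\delta M_L$ with
\[
\Big|\theta x-\sum_i(v_i^+-u_i^-)-r\Big|\le C .
\]
Let $\bar h=h-p$, so that $\bar h(\theta x)=D(\theta x)$. By \eqref{eq:major}, \eqref{eq:cheap} and (A2),
\[
\bar h(r)\le s(r)+C\rho(4k\delta n)\le2k\delta LR+C\delta^\alpha R .
\]
Since $p$ is linear, \eqref{eq:round} now gives
\begin{equation}\label{eq:glue}
D(\theta x)\le\sum_i\bar h(v_i^+-u_i^-)+2k\delta LR+C\delta^\alpha R+C .
\end{equation}

For each deterministic $\ell$, let $Y'_\ell$ be the maximum of $|T(y,z)-\E T(y,z)|$ over $(y,z)\in\cG_{\ell,\delta}$. We bound the square of this maximum by the sum of the squares. By \eqref{eq:net} and \eqref{eq:smallV}, this gives $\|Y'_\ell\|_2\le C\kappa\delta^{-d}R$. Moreover, by \eqref{eq:round} and Lemma \ref{lem:chain},
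\[
\bar h(v_i^+-u_i^-)\le S(u_i^-,v_i^+)+Y'_L+C\le S(u_i,v_i)+6\delta LR+Z_{L,\delta}+Y'_L+C .
\]

\smallskip\noindent
\textit{Step 3.} (Taking expectations.) Combining the last display with \eqref{eq:cut} and \eqref{eq:glue}, we find
\[
D(\theta x)\le\tfrac12S(0,x)+C\big(\delta LR+\delta^\alpha R+Z_{L,\delta}+Y'_L+1+\tau+n\one_{\Omega_x^c}\big).
\]
This also holds off $\Omega_x$, because $D(\theta x)\le Cn$ and $S(0,x)\ge-Cn$. The cut points no longer appear, so no measurable selection is needed. Now take expectations. We have $\E S(0,x)=D(x)$. The other terms are bounded using Proposition \ref{prop:confine}, Lemma \ref{lem:orlicz}(3), \eqref{eq:tau} and \eqref{eq:bad}, and \eqref{eq:half} follows.
\end{proof}

\begin{proposition}\label{prop:VtoD}
For every $\eta>0$ there is $\kappa>0$, independent of $\rho$, such that the following holds. If $\rho(1)\ge1/\kappa$ and \eqref{eq:smallV} holds, then $D(y)\le\eta\rho(|y|)$ for all $y\in\R^d$.
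\end{proposition}

\begin{proof}
Let $B=\sup_yD(y)_+/\rho(|y|)$, which is finite by \eqref{eq:major}. Put $\eta'=(1-2^{\beta-1})\eta$. Choose first $\delta$ and then $\kappa$ so that the last term of \eqref{eq:half} is at most $\eta'R/2$. Let $n_1=\max\{n_0,\delta^{-2}\}$.

If $|y|\ge n_1$, apply Lemma \ref{lem:half} to $x=y/\theta$. Since $|y|\le|x|\le2|y|$, we have $R\le2^\beta\rho(|y|)$, and therefore
\[
D(y)\le(2^{\beta-1}B+\eta')\rho(|y|).
\]
If $|y|<n_1$, then $D(y)\le Cn_1\le\eta'\rho(1)$, after decreasing $\kappa$. Hence $B\le2^{\beta-1}B+\eta'$, that is, $B\le\eta$.
\end{proof}

\section{Lower bound for the nonrandom fluctuations}\label{sec:lower}

We now prove a converse to Proposition \ref{prop:VtoD}.

\begin{proposition}\label{prop:DtoV}
For every $\kappa\in(0,1)$ there is $\eta>0$, independent of $\rho$, such that the following holds. If $\rho(1)\ge1/\eta$, $x\in\Z^d\setminus\{0\}$ and $D(x)\le\eta\rho(|x|)$, then $V(x)\le\kappa\rho(|x|)$.
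\end{proposition}

\begin{proof}
Let $k\ge2/\kappa$ be an integer, to be chosen in terms of $\kappa$. Take $\ell\in\cD$ with $K\log k\le\ell\le2K\log k$, where $K\ge2$ is a constant fixed in Step 1. If $n<\max\{n_0,\ell\}$, then $V(x)\le Cn\le\kappa\rho(1)$ for small $\eta$. So we assume that $n\ge\max\{n_0,\ell\}$ and $V(x)>\kappa R$, and we show that $D(x)\ge R/k$. Taking $\eta<1/k$ then completes the proof.

\smallskip\noindent
\textit{Step 1.} (Confined blocks.) For $y\in\Z^d$, let $\zeta_y=S(y,y+x)$. Let $T^y$ be the passage time from $y$ to $y+x$ over paths in $y+\Lambda M_\ell$, with $T^y=\infty$ if there is no such path. Set
\[
\xi_y=\min\{T^y-g(x),\,\ell R\}.
\]
This is a nondecreasing function of the weights in $y+\Lambda M_\ell$, and $|\xi_y-\zeta_y|\le|\zeta_y|+\ell R$. By Proposition \ref{prop:confine}, Lemma \ref{lem:local} and \eqref{eq:major}, we have $\P(\xi_y\ne\zeta_y)\le Ce^{-c\ell}$. H\"older's inequality gives
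\begin{equation}\label{eq:xizeta}
\|\xi_y-\zeta_y\|_4\le C\ell e^{-c\ell}R\le R/k ,
\end{equation}
provided that $K$ is large enough, independently of $k\ge2$. In particular,
\[
\Var\xi_y\ge\kappa^2R^2/4,\qquad\|\xi_y\|_4\le CR,\qquad\E\xi_y\le D(x)+R/k .
\]

\smallskip\noindent
\textit{Step 2.} (Two independent corridors.) Since $d\ge2$, there is a linear functional $f\ne0$ with $f(x)=0$. Let $w$ maximize $f$ on $M_\ell$, so that $f(w)>0$. By rounding each coordinate of $3\Lambda w$ in the appropriate direction, we find $z\in\Z^d$ with $|z-3\Lambda w|\le1$ and $f(z)\ge3\Lambda f(w)$. Define
\[
\Sigma=\sum_{i=0}^{k-1}\xi_{ix},\qquad\Sigma'=\sum_{i=0}^{k-1}\xi_{z+ix}.
\]
The first sum depends only on edges in $\{f\le\Lambda f(w)\}$, and the second only on edges in $\{f\ge2\Lambda f(w)\}$. Hence $\Sigma$ and $\Sigma'$ are independent, and they have the same law.

By Harris's inequality, $\Var\Sigma\ge k\kappa^2R^2/4$. The variables $\xi_{ix}$ with $i$ in one residue class modulo $2\Lambda+1$ depend on disjoint boxes, so they are independent. Expanding the fourth moment within each class gives $\|\Sigma-\E\Sigma\|_4\le C\sqrt kR$. By H\"older's inequality,
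\[
\E|\Sigma-\Sigma'|\ge\frac{\|\Sigma-\Sigma'\|_2^3}{\|\Sigma-\Sigma'\|_4^2}\ge c\kappa^3\sqrt kR .
\]
Consequently,
\begin{equation}\label{eq:gain}
\E\min\{\Sigma,\Sigma'\}=\E\Sigma-\tfrac12\E|\Sigma-\Sigma'|\le kD(x)+R-c\kappa^3\sqrt kR .
\end{equation}

\smallskip\noindent
\textit{Step 3.} (Choosing the faster corridor.) Let $a=-3\Lambda x$ and $b=(k+3\Lambda)x$. For both $y=0$ and $y=z$,
\[
S(a,b)\le S(a,y)+\sum_{i=0}^{k-1}\zeta_{y+ix}+S(y+kx,b).
\]
The first and last terms correspond to the displacements $3\Lambda x\pm y$. By \eqref{eq:cheap}, these have length at most $Cn$ and satisfy $s(3\Lambda x\pm y)\le3\Lambda\ell R+C$. By \eqref{eq:major}, both terms have $L^1$ norm at most $C\ell R$.

We minimize over the two values of $y$ and take expectations. Using Proposition \ref{prop:known}(1), \eqref{eq:xizeta} and \eqref{eq:gain}, we arrive at
\[
0\le D(b-a)=\E S(a,b)\le kD(x)+\big(C\log k-c\kappa^3\sqrt k\big)R .
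\]
Choose $k$ so that $c\kappa^3\sqrt k-C\log k\ge1$. Then $D(x)\ge R/k$, as required.
\end{proof}

\section{Exponential concentration and proofs of the main results}\label{sec:final}

\subsection{Improvement of a majorant}\label{sec:improve}
We first show that, beyond a large multiple of $R$, the tails are lighter than \eqref{eq:major} requires. No smallness of $V$ or $D$ is needed for this.

\begin{lemma}\label{lem:tail}
There are constants $K$ and $n_2$, independent of $\rho$, such that
\[
\big\|\big(|T(0,x)-g(x)|-KR\big)_+\big\|_\psi\le R/8\qquad\text{for all }x\in\Z^d\text{ with }n\ge n_2 .
\]
\end{lemma}

\begin{proof}
Let $k\ge2$ be an integer to be chosen, and set
\[
m=n/k,\qquad\delta=k^{-2(d+1)/\alpha},\qquad n_2=\max\{n_0,\delta^{-2}\}.
\]
For $n\ge n_2$ we have $m\ge1$, $\delta n\le m$, $1\le\rho(m)\le k^{-\alpha}R$ and $R\ge k^{4(d+1)}$. In this proof, $C$ does not depend on $k$, while $C_k$ may.

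\smallskip\noindent
\textit{Step 1.} (Upper tail.) For $0\le i<k$, let
\[
X_i=\big|T_m(ix/k,(i+1)x/k)-g(x/k)\big| .
\]
Then $S(0,x)\le\sum_iX_i$. By Lemma \ref{lem:local} and \eqref{eq:major}, $\|X_i\|_\psi\le Ck^{-\alpha}R$. The $X_i$ with $i$ in one residue class modulo $2\Lambda+1$ are independent. Lemma \ref{lem:orlicz}(2) gives
\begin{equation}\label{eq:up}
S(0,x)\le C_kR+W,\qquad W\ge0,\qquad\|W\|_\psi\le Ck^{-\alpha}R .
\end{equation}

\smallskip\noindent
\textit{Step 2.} (Local variables for the lower tail.) Consider the cubes $q=m(j+[0,1)^d)$, $j\in\Z^d$, that meet $Q(0,\Lambda n)$. Their number is $N\le Ck^d$. For $\ell\in\cD$, let $\cG_{q,\ell}\subset\cG_{\ell,\delta}$ consist of the pairs $(u^-,v^+)$ with $u,v\in\Lambda M_\ell$, $u\in q$ and $|v-u|\le2m$. By \eqref{eq:net}, such a pair satisfies $|u^--u|\le4m$ and $|v^+-u^-|\le10m$. With the convention that an empty maximum is $0$, define
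\[
X_{q,\ell}=\max_{(y,z)\in\cG_{q,\ell}}\big|T_{10m}(y,z)-g(z-y)\big|,\qquad
E_\ell=\max_q\max_{(y,z)\in\cG_{q,\ell}}\big(T_{10m}(y,z)-T(y,z)\big).
\]
Since $\log(2\#\cG_{\ell,\delta})\le C\log k$, Lemmas \ref{lem:orlicz}(1) and \ref{lem:local} give
\[
\|X_{q,\ell}\|_\psi\le Ck^{-\alpha}(\log k)R,\qquad\|E_\ell\|_\psi\le C\log k .
\]
The variable $X_{q,\ell}$ depends only on edges within distance $(10\Lambda+4)m$ of $q$. For fixed $\ell$, these variables therefore split into at most $C$ families of independent variables. By Lemma \ref{lem:orlicz}(2),
\begin{equation}\label{eq:sumq}
\sum_qX_{q,\ell}\le C_kR+W_\ell,\qquad W_\ell\ge0,\qquad\|W_\ell\|_\psi\le Ck^{-\alpha}(\log k)R ,
\end{equation}
with constants independent of $\ell$.

\smallskip\noindent
\textit{Step 3.} (Lower tail.) On $\Omega_x$, take a geodesic from $0$ to $x$ and put $u_0=0$. Given $u_i\ne x$, consider the last vertex of the geodesic in the cube that contains $u_i$. Let $u_{i+1}$ be the next vertex, or $x$ if there is none. The procedure ends at some $u_r=x$. The points $u_0,\dots,u_{r-1}$ lie in distinct cubes $q_0,\dots,q_{r-1}$, so $r\le N$. Also $|u_{i+1}-u_i|\le2m$.

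Apply Lemma \ref{lem:chain} at the level $L$. Since $p\le g$,
\[
S(u_i,u_{i+1})\ge S(u_i^-,u_{i+1}^+)-6\delta LR-Z_{L,\delta}\ge-X_{q_i,L}-E_L-6\delta LR-Z_{L,\delta}.
\]
Summing over $i$ and using \eqref{eq:sumq}, we obtain
\begin{equation}\label{eq:down}
-S(0,x)\le C_kR+W',\qquad W':=W_L+N\big(E_L+6\delta LR+Z_{L,\delta}\big)+Cn\one_{\Omega_x^c}.
\end{equation}
The last term makes the inequality valid off $\Omega_x$ too. Recall that $\delta\le\delta^{\alpha/2}=k^{-d-1}$ and $R\ge k^{4(d+1)}$. Proposition \ref{prop:confine}, Lemma \ref{lem:orlicz}(3) and \eqref{eq:bad} then give
\[
\|W'\|_\psi\le Ck^{-\alpha}(\log k)R+Ck^d\big(\log k+k^{-d-1}R\big)\le Ck^{-\alpha}(\log k)R .
\]
By \eqref{eq:up} and \eqref{eq:down}, $|S(0,x)|\le C_kR+W+W'$. It remains to fix $k$ so large that $\|W+W'\|_\psi\le R/8$.
\end{proof}

\begin{proposition}\label{prop:improve}
There is $\eta_0\in(0,\frac12)$, independent of $\rho$, such that the following holds. If $\rho(1)\ge1/\eta_0$ and
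\[
\E|T(0,x)-g(x)|\le\eta_0\rho(|x|)\qquad\text{for all }x\in\Z^d,
\]
then $\frac34\rho$ is a majorant.
\end{proposition}

\begin{proof}
Let $x\in\Z^d$ with $n\ge n_2$, and let $X=\min\{|T(0,x)-g(x)|,KR\}$, with $K$ from Lemma \ref{lem:tail}. Since $e^t\le1+te^t$ for $t\ge0$,
\[
\E e^{8X/R}\le1+8\eta_0e^{8K}\le2
\]
when $\eta_0$ is small. Thus $\|X\|_\psi\le R/8$, and Lemma \ref{lem:tail} gives
\[
\|T(0,x)-g(x)\|_\psi\le\tfrac14\rho(|x|).
\]
For small $\eta_0$ this also holds when $|x|<n_2$, since the left-hand side is then at most $Cn_2$.

Now let $u,v\in\R^d$, and apply this bound to $x=[v]-[u]$. Since $\rho(t+1)\le2\rho(t)$ for $t\ge0$, we get
\[
\|T(u,v)-g(v-u)\|_\psi\le\tfrac12\rho(|v-u|)+C\le\tfrac34\rho(|v-u|),
\]
after decreasing $\eta_0$ once more.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

\begin{proof}
Integrating the tail bound shows that (iv) implies (ii) and (iii). By Chebyshev's inequality, (ii) implies (i). We now assume (i) or (iii) and prove (iv). We may normalize $\sigma(1)=1$.

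For $\e>0$, the function $\sigma_\e(t)=\sigma(t)+\e t^\beta$, $t\ge1$, satisfies (A2) with the same exponents. Let
\[
A_\e=\sup_{u,v\in\R^d}\frac{\|T(u,v)-g(v-u)\|_\psi}{\sigma_\e(|v-u|)} .
\]
Since $\beta\ge3/4$, Proposition \ref{prop:known}(3)--(4) and Lemma \ref{lem:local} show that $A_\e<\infty$. We claim that $A_\e<A^*$ for some $A^*$ independent of $\e$. Letting $\e\to0$ then gives
\begin{equation}\label{eq:final}
\|T(u,v)-g(v-u)\|_\psi\le A^*\sigma(|v-u|)\qquad\text{for all }u,v\in\R^d,
\end{equation}
which implies (iv).

Take $\eta_0$ from Proposition \ref{prop:improve}. Let $\kappa\le\eta_0/2$ be given by Proposition \ref{prop:VtoD} for $\eta=\eta_0/2$. We will choose $A^*\ge1/\kappa$. Suppose that $A_\e\ge A^*$. Then $\rho=A_\e\sigma_\e$ is a majorant, with $\rho(1)\ge A^*$ and $\sigma\le\rho/A^*$. We check that \eqref{eq:smallV} holds if $A^*$ is large enough.

\smallskip\noindent
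\textit{Case 1: (iii) holds.} Then $D(x)\le K_1\sigma(|x|)\le(K_1/A^*)\rho(|x|)$ on $\Z^d$ for some $K_1$. For large $A^*$, Proposition \ref{prop:DtoV} gives \eqref{eq:smallV}.

\smallskip\noindent
\textit{Case 2: (i) holds.} Let $T'$ be an independent copy of $T(0,x)$. By tightness, for every $\epsilon_1>0$ there is $K_1$ such that $\P(|T(0,x)-T'|>K_1\sigma(|x|))\le\epsilon_1$ for all $x$. By H\"older's inequality and \eqref{eq:major},
\[
V(x)\le\|T(0,x)-T'\|_2\le K_1\sigma(|x|)+\epsilon_1^{1/4}\|T(0,x)-T'\|_4\le\Big(\frac{K_1}{A^*}+C\epsilon_1^{1/4}\Big)\rho(|x|).
\]
Choosing first $\epsilon_1$ and then $A^*$ gives \eqref{eq:smallV}.

\smallskip
In both cases the choice of $A^*$ does not depend on $\e$. Since $D\ge0$ on $\Z^d$, Proposition \ref{prop:VtoD} yields
\[
\E|T(0,x)-g(x)|\le V(x)+D(x)\le\eta_0\rho(|x|)\qquad\text{for all }x\in\Z^d .
\]
By Proposition \ref{prop:improve}, $\frac34A_\e\sigma_\e$ is a majorant. This contradicts the definition of $A_\e$ and proves the claim.
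\end{proof}

\subsection{Proofs of Theorems \ref{thm:rate} and \ref{thm:exp} and of Corollary \ref{cor:wander}}

\begin{proof}[Proof of Theorem \ref{thm:rate}]
The function $\sigma(t)=\sqrt{t/(2+\log t)}$ satisfies $\frac14\le t\sigma'(t)/\sigma(t)\le\frac12$ for $t\ge1$, so (A2) holds. Condition (ii) of Theorem \ref{thm:main} follows from Proposition \ref{prop:known}(3). Conditions (iii) and (iv), together with $h\ge g$, are the assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exp}]
Changing finitely many weights changes $T(0,\cdot)$ by a bounded function. By Kolmogorov's zero-one law, $\chi'$ is therefore almost surely constant.

Let $a\in(0,1)$ and $\sigma(t)=t^a$. If $\chi<a$ or $\chi_\psi<a$, then (ii) holds. If $\gamma<a$, then (iii) holds. If $\chi'<a$, then $(T(0,x)-g(x))/|x|^a\to0$ almost surely, so (i) holds. In each case Theorem \ref{thm:main} gives (iv). In turn, (iv) implies $\chi,\gamma,\chi_\psi\le a$, and it implies $\chi'\le a$ by the Borel--Cantelli lemma. The four exponents are nonnegative and $\chi\le1/2$, so they are equal.
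\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:wander}]
Here constants may depend on $\sigma$. By \eqref{eq:final}, $\rho=A^*\sigma$ is a majorant. Take $x=r\nu$. After enlarging $C$, we may assume that $n=|x|\ge n_0$. Since $g(y)\ge g(\nu)|y|_2$ for all $y$, we may choose $p(y)=g(\nu)\,\nu\cdot y$. If $y^\perp$ denotes the component of $y\ne0$ orthogonal to $\nu$, then
\[
s(y)\ge g(\nu)\big(|y|_2-\nu\cdot y\big)\ge g(\nu)\frac{|y^\perp|_2^2}{2|y|_2}.
\]
Taking $y=x+w$ shows that $|w^\perp|_2^2\le C\ell r\sigma(r)$ for all $w\in M_\ell$. Hence $\Delta_r^2\le CLr\sigma(r)$ on $\Omega_x$. The tail bound follows from Proposition \ref{prop:confine} and $\P(\Omega_x^c)\le Ce^{-cr}$. For the last assertion, use the scale $\sigma$ from the proof of Theorem \ref{thm:rate}.
\end{proof}

\appendix
\section{Proofs of the preliminary facts}

By Jensen's inequality,
\begin{equation}\label{eq:jensen}
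\E e^{|X|/b}\le K\ \text{ with }K\ge2\qquad\Longrightarrow\qquad\|X\|_\psi\le b\log_2K .
\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:orlicz}]
(1) We have $\E\exp(\max_i|X_i|/b)\le2N$, and \eqref{eq:jensen} applies.

(2) Let $W_i=(|X_i|-b\log(4N))_+$. Then $\E e^{W_i/b}\le1+1/(2N)$. By independence, the sum $W^*$ of the $W_i$ over one family satisfies $\E e^{W^*/b}\le e^{1/2}\le2$. Take $W=\sum_iW_i$ and use the triangle inequality.

(3) The bound on $\|L\|_\psi$ follows from \eqref{eq:jensen}. Let $b=\sup_\ell\|X_\ell\|_\psi$. By the Cauchy--Schwarz inequality,
\[
\E e^{|X_L|/(2b)}\le\sum_\ell\sqrt{2\P(L=\ell)}\le C,\qquad
\E|X_L|\le\sum_\ell\|X_\ell\|_2\sqrt{\P(L=\ell)} .
\]
Both remaining claims follow.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:local}]
Fix a coordinatewise monotone path from $[u]$ to $[v]$. It has at most $2dm$ edges and lies in $Q(u,3m)$. Let $\Theta$ be its total weight, so that $T(u,v)\le T_m(u,v)\le\Theta$. With $\varphi(\lambda)=\E e^{\lambda\omega_e}$, we have $\E e^{\lambda\Theta}\le\varphi(\lambda)^{2dm}$. Hence $\|\Theta\|_\psi\le Cm$, and $\P(\Theta\ge C_1m)\le e^{-m}$ for a suitable $C_1$.

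A path from $[u]$ that leaves $Q(u,\Lambda m)$ has at least $(\Lambda-1)m$ edges. Choose $\Lambda\ge3$ with $c_0(\Lambda-1)>C_1$. By Proposition \ref{prop:known}(2), the event $B$ that some geodesic leaves this box has probability at most $Ce^{-cm}$. Finally, $0\le T_m(u,v)-T(u,v)\le\Theta\one_B$, and
\[
\E e^{\lambda\Theta\one_B}\le1+\P(B)^{1/2}\varphi(2\lambda)^{dm}\le C
\]
for a small $\lambda>0$ independent of $m$. We conclude by \eqref{eq:jensen}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:burago}]
We recall the standard argument. For $y$ in the unit sphere of $\R^{k+1}$, put $t_i=t(y_1^2+\dots+y_i^2)$ and $t_0=0$. The map
\[
y\longmapsto\sum_{i=1}^{k+1}\operatorname{sgn}(y_i)\big(\xi(t_i)-\xi(t_{i-1})\big)\in\R^k
\]
is continuous and odd. By the Borsuk--Ulam theorem, it vanishes at some $y$. For this $y$, the increments with $y_i>0$ and those with $y_i<0$ each add up to $\frac12(\xi(t)-\xi(0))$. One of the two groups has at most $k$ members, and we complete it with intervals reduced to points.
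\end{proof}

\end{document}
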